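# From Coulomb particles to the kinetic incompressible Euler equation at Debye length 1/log N

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the kinetic incompressible Euler equation from Newton's equations for $N$ charges in dimensions two and three, for Debye lengths $\varepsilon\ge A/\log N$. In dimension two the particles are point charges, with no cutoff. In dimension three the cutoff radius may be as small as $N^{-7/16+\eta}$, which is new even at fixed Debye length. The proof follows the likelihood ratio between the particle law and a product law along each trajectory, up to a stopping time.

## 1. Introduction

### 1.1 Setting

Let $d\in\{2,3\}$ and $z=(x,v)\in\mathbb T^d\times\mathbb R^d$, with $|x|$ the distance on the torus. Let $-\Delta G=\delta_0-1$ and $K=-\nabla G$. Fix a smooth radial probability density $\chi$ supported in the unit ball. Put $\chi_r=r^{-d}\chi(\cdot/r)$, $K_r=\chi_r*\chi_r*K$ and $K_0=K$.

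For $0<\varepsilon\le1$ and $\lambda=\varepsilon^{-2}$, consider
$$\dot x_i=v_i,\qquad \dot v_i=\frac\lambda N\sum_{j\ne i}K_r(x_i-x_j),\qquad \mu^N_t=\frac1N\sum_i\delta_{z_i(t)}.\tag{1}$$
The associated Vlasov–Poisson equation is
$$\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\qquad E=\lambda K*\rho_f,\qquad \rho_f=\int f\,dv.\tag{2}$$
Its formal limit as $\varepsilon\to0$ is the kinetic incompressible Euler equation (called kinetic isothermal Euler in [GPI]):
$$\partial_tf+v\cdot\nabla_xf-\nabla_xU\cdot\nabla_vf=0,\qquad\rho_f=1.\tag{3}$$

We consider probability solutions $f_\varepsilon$ of (2) on $[0,T]$ with two properties.

**(H1)** $\sup_{t\le T}\|\rho_{f_\varepsilon}(t)\|_{C^2}\le M$.

**(Q)** There are a weak solution $f_*$ of (3) and correctors $\mathcal R_\varepsilon(t,x)$, uniformly Lipschitz in $x$, with $\sup_{t\le T}W_1(\tilde f_\varepsilon(t),f_*(t))\to0$. A tilde denotes push-forward by $(x,v)\mapsto(x,v-\mathcal R_\varepsilon(t,x))$.

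Grenier's theorem ([Gr]; see [HKI1, GPI] for the Wasserstein form) supplies such families. Let $\|u\|_\omega=\sum_k|\hat u(k)|e^{c_0|k|}$ with $c_0>0$. Suppose that:

- the data $f_{0,\varepsilon}$ are supported in a fixed ball in $v$;
- $\sup_v\|f_{0,\varepsilon}(\cdot,v)\|_\omega$ and $\varepsilon^{-1}\|\rho_{f_{0,\varepsilon}}-1\|_\omega$ are bounded;
- $f_{0,\varepsilon}$ and $\varepsilon^{-1}(\rho_{f_{0,\varepsilon}}-1)$ converge as distributions.

Then (H1) and (Q) hold for some $M,T>0$ and all small $\varepsilon$.

### 1.2 Previous results

**The combined limit.** Griffin-Pickering and Iacobelli [GPI] derived (3) from (1) for analytic data and very small rough perturbations of them. For $d=1$ they treat point charges with $\varepsilon\ge A/\log N$. For $d=2,3$ they need
$$r<\exp(-C\varepsilon^{-2-d\zeta}),\qquad \zeta>2\ \ (d=2),\qquad\zeta\ge38/3\ \ (d=3).$$
For independent initial particles they also need $r\ge N^{-1/(d(d+2))+\eta}$.

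Iacobelli [I] later enlarged the admissible perturbations in the limit from (2) to (3). For monokinetic data, where (3) reduces to the Euler equation, point charges and polynomially small $\varepsilon$ are treated in [HKI2, RS]. I know of no improvement of the scalings of [GPI] for general kinetic solutions of (3).

**Fixed $\varepsilon$, in the whole space.** Duerinckx and Jabin [DJ] derived the two-dimensional Vlasov–Poisson equation without cutoff, for both signs of the force, and identified the fluctuations. Their theorem gives no rate for the marginals and no explicit relation between $\varepsilon$ and $N$.

In dimension three, the best cutoff is $N^{-5/12+\eta}$, due to Feistl-Held and Pickl [FP], after $N^{-1/3+\eta}$ in [LP]. Nam and Nguyen [NN] treat all sub-Coulomb forces in dimension three in the presence of a vanishing noise.

### 1.3 New results

For random data we use one more hypothesis, similar to one in [NN].

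**(H2)** $f_0\in C^2$, $\quad f_0\le e^{M/\varepsilon-2|v|}$, $\quad|\nabla f_0|+|\nabla^2f_0|\le e^{M/\varepsilon}f_0^{1-\theta}$.

This does not restrict the solutions of (3) that can be reached. Convolve Grenier's data in $(x,v)$ with the bump $b(z)=ce^{-1/(1-|z|^2)}\mathbf 1_{|z|<1}$, rescaled to width $\varepsilon$. The new data are in Grenier's class and have the same limit. They satisfy (H2) for any $\theta\in(0,1)$ and a suitable $M$, by Jensen's inequality and $|\nabla b|+|\nabla^2b|\le C_\theta b^{1-\theta}$.

In the following theorems, $\eta\in(0,1/16]$ is arbitrary, $\theta=\theta(\eta)>0$ is small, and $A=A(\eta,M,T,\chi)$ is large.

**Theorem 1 (combined limit).** *Let $(f_\varepsilon)$ satisfy (H1) and (Q). Let $\varepsilon=\varepsilon_N\to0$ and $r=r_N$. Then*
$$\sup_{t\le T}W_1\big(\tilde\mu^N_t,f_*(t)\big)\longrightarrow0$$
*in each of the following two cases.*

*(a) Almost surely, if (H2) holds, the $z_i(0)$ are independent with law $f_{0,\varepsilon}$, and*
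$$\varepsilon\ge\frac A{\log N},\qquad\begin{cases}0\le r\le N^{-1/4}&(d=2),\\ N^{-7/16+\eta}\le r\le N^{-1/4}&(d=3).\end{cases}\tag{4}$$

*(b) For all initial configurations such that*
$$0<r\le e^{-A/\varepsilon},\qquad W_2(\mu_0^N,f_{0,\varepsilon})\le e^{-A/\varepsilon}r^{1+d/2}.\tag{5}$$

For random data the comparison with [GPI] is as follows.

| | Cutoff in [GPI] | Cutoff here | Smallest $\varepsilon$ in [GPI] | Smallest $\varepsilon$ here |
|---|---|---|---|---|
| $d=2$ | $N^{-1/8+}$ | none | $(\log N)^{-1/6+}$ | $A/\log N$ |
| $d=3$ | $N^{-1/15+}$ | $N^{-7/16+}$ | $C(\log N)^{-1/40}$ | $A/\log N$ |

Part (b) is the counterpart of the deterministic theorem of [GPI], with $\varepsilon^{-1}$ in place of $\varepsilon^{-2-d\zeta}$. Taking $r=e^{-A/\varepsilon}$, it allows arbitrary rough perturbations of size $e^{-C/\varepsilon}$.

**Theorem 2 (quantitative mean-field limit).** *Let $f$ solve (2) and satisfy (H1) and (H2). Assume (4), and let the $z_i(0)$ be independent with law $f_0$. With probability at least $1-\exp(-N^{\eta/100})$,*
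$$\sup_{t\le T}W_1(\mu^N_t,f_t)\le N^{-1/(2d)+\eta}.$$
*Moreover, for $t\le T$ and $k\le N$, the law $F_{N,k}(t)$ of $(z_1(t),\dots,z_k(t))$ satisfies*
$$\|F_{N,k}(t)-f_t^{\otimes k}\|_{L^1}\le\begin{cases}\sqrt k\,N^{-1/2+\eta}&(d=2),\\ \sqrt k\,N^{-3/8+\eta}&(d=3).\end{cases}$$

**Theorem 3.** *Let $f$ solve (2) and satisfy (H1). Under (5), $\sup_{t\le T}W_2(\mu^N_t,f_t)\le2r$.*

Theorem 1 follows from Theorems 2 and 3, property (Q) and the Borel–Cantelli lemma, because the filtering maps are uniformly Lipschitz.

Theorem 2 also applies at $\varepsilon=1$. For periodic data satisfying (H1) and (H2), it gives a total variation rate for planar point charges, and it raises the three-dimensional cutoff exponent from $5/12$ to $7/16$.

We do not remove the cutoff in dimension three. Two-stream instabilities amplify perturbations by $e^{ct/\varepsilon}$, so the order $1/\log N$ is expected to be optimal (compare [HN]), but we do not prove this.

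### 1.4 Method

As long as the log-likelihood ratio stays below $m$, the particles inherit every property that fails with probability much smaller than $e^{-m}$ for independent particles. We show that these properties keep the ratio well below $m$.

The derivative of the ratio is the quadratic statistic of the relative entropy method of Jabin and Wang [JW]. Its singular part is averaged in time, as in [HJ]; related gains drive [DJ, NN]. The closest planar encounters are handled by a few-body estimate built on a classical Morawetz functional.

Sections 2–6 prove Theorem 2. Section 7 proves Theorem 3.

## 2. Set-up

### 2.1 Parameters

Constants $C$ depend only on $M,T,\chi$. Since $\varepsilon\le1$ and $\varepsilon\log N\ge A$, taking $A$ large makes $N$ as large as we wish. It also gives $\lambda\le(\log N)^2$ and $e^{C/\varepsilon}\le N^\theta$ for each constant $C$ below. Set
$$R=N^{\eta/100},\qquad(\ell,\delta)=\begin{cases}(N^{-3/4},\,N^{-9/8})&(d=2),\\(N^{-1/4},\,N^{-7/16+\eta})&(d=3),\end{cases}$$
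$$m=R^6\ell^{2-d},\qquad\tau=\frac\ell R,\qquad\alpha=\frac{m\ell^{1-d}}N=R^6N^{-1/4},\qquad\Theta=\frac{m\delta^{1-d}}N.$$
Thus $\Theta=R^6N^{1/8}$ for $d=2$, and $\Theta=R^6N^{1/8-2\eta}$ for $d=3$. Direct substitution gives $\delta\le\ell\le\alpha\le1/R$, $\Theta\ge1$, $m\le\sqrt N$, and
$$\frac{m\delta^{2-d}}{N\tau}\le\frac1R,\qquad\tau\Theta^2\le\frac1R,\qquad N\alpha\tau\ell\le\frac mR,\qquad\tau\delta^{2-d}\le\frac mR.\tag{6}$$

We write $X\prec Y$ if $X\le N^{c\theta}Y$ for a numerical constant $c$. This absorbs $C$, $\lambda$, $\log N$ and $e^{C/\varepsilon}$. Only finitely many values of $c$ occur. We fix $\theta=\theta(\eta)$ so small that all these factors $N^{c\theta}$ are at most $R^{1/2}$.

We also write $x_{ij}=x_i-x_j$ and $v_{ij}=v_i-v_j$.

### 2.2 The likelihood ratio

Let $\Phi_{t,s}=(X_{t,s},V_{t,s})$ be the characteristic flow of (2) from time $s$ to time $t$. By (H1), $\|E\|_{C^2}\le C\lambda$. Choose $b=C/\varepsilon$ with $b^2\ge\lambda+\|\nabla E\|_\infty$. The variational equations give
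$$|\nabla_vX_{t,s}|\le b^{-1}\sinh(b|t-s|),\qquad|\nabla\Phi_{t,s}|+|\nabla^2\Phi_{t,s}|\le e^{C/\varepsilon}.\tag{7}$$

Let $\omega=ce^{-\sqrt{1+|v|^2}}$ be a probability density on phase space. Define
$$g_0=(1-\tfrac1N)f_0+\tfrac1N\omega,\qquad g_t=g_0\circ\Phi_{0,t},\qquad\rho_t=\int g_t\,dv.$$
We have $f_0\le2g_0$ and $\omega\le Ng_0$. So (H2) gives $f_0^{1-\theta}\prec f_0^{1-2\theta}\omega^{2\theta}\prec g_0$, and hence $|\nabla g_0|+|\nabla^2g_0|\prec g_0$.

Along $\Phi$, velocities change by at most $C\lambda$. The spatial density of $\omega\circ\Phi_{0,t}$ is therefore at most $C\lambda^d$. It follows that
$$\rho_t\le2M,\qquad g_t+|\nabla\log g_t|+|\nabla^2\log g_t|\prec1,\qquad\int|v|^2g_t\prec1.\tag{8}$$
Since $\chi$ is even, $|\chi_r*\chi_r*E-E|\le C\lambda r^2$. As $r\le N^{-1/4}$,
$$\beta_t:=\lambda(1-\tfrac1N)K_r*\rho_t-E_t\quad\text{satisfies}\quad\|\beta_t\|_\infty\prec N^{-1/2}.\tag{9}$$

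Note that $f_0^{\otimes N}\le4g_0^{\otimes N}$. Until the end of Section 6, we give $Z(0)=(z_i(0))_i$ the law $g_0^{\otimes N}$.

The flow of (1) is global and preserves volume. For $r=0$ this holds on configurations with distinct positions, because conservation of energy prevents collisions. Define
$$L_t=\sum_i\big[\log g_0(z_i(0))-\log g_t(z_i(t))\big],\qquad T_*=\sup\{t\le T:\ L_s\le m\text{ for all }s\le t\}.$$
For a fixed $t$ and a Borel set $B$, the change of variables $Z(0)\mapsto Z(t)$ gives
$$\mathbb P\big(Z(t)\in B,\ L_t\le m\big)\le e^m\,g_t^{\otimes N}(B).\tag{10}$$

### 2.3 Transported observables

Let $\nu_t=\mu^N_t-g_t$ and
$$D_i=\dot v_i-E_t(x_i)=\frac\lambda N\sum_{j\ne i}\big[K_r(x_{ij})-K_r*\rho_t(x_i)\big]+\beta_t(x_i).\tag{11}$$
For a symmetric kernel $h(z,z')$, put
$$\pi_th(z,z')=h(z,z')-\int h(z,\cdot)g_t-\int h(\cdot,z')g_t+\iint h\,g_tg_t,\qquad U_t[h]=\frac1N\sum_{i\ne j}\pi_th(z_i,z_j).$$

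Given a transported function $\phi_t=\phi_0\circ\Phi_{0,t}$ and an odd vector field $H$ on the torus, set
$$a_t=\nabla_v\phi_t,\qquad J_t=\int a_tg_t\,dv,\qquad h^H_t(z,z')=\tfrac12H(x-x')\cdot\big(a_t(z)-a_t(z')\big).$$
Write $\|a\|=1+\sup_t(\|a_t\|_\infty+\|\nabla a_t\|_\infty)$ and $H*J=\sum_nH_n*J_n$. Expanding $\pi_t$ and using the oddness of $H$, we get
$$\frac1N\sum_{i\ne j}H(x_{ij})\cdot a_t(z_i)=U_t[h^H_t]+\frac{N-1}N\sum_ia_t(z_i)\cdot H*\rho_t(x_i)-(N-1)\langle H*J_t,\nu_t\rangle.\tag{12}$$
Since $\frac d{dt}\phi_t(z_i)=a_t(z_i)\cdot D_i$, this yields
$$\frac d{dt}\sum_i\phi_t(z_i)=\lambda U_t[h_t^{K_r}]-\lambda(N-1)\langle K_r*J_t,\nu_t\rangle+\sum_ia_t(z_i)\cdot\beta_t(x_i).\tag{13}$$

We use a finite family $\mathcal F$ of transported functions. Its first member is $\phi=\log g$. For this member $J=0$ and $\|a\|\prec1$.

To define the others, let $\mathcal P$ be the space of real mean-zero trigonometric polynomials with frequencies $|k|\le R$, normed by $\|\nabla\psi\|_2$. Let $\mathcal N$ be a $\frac12$-net of its unit sphere with at most $e^{CR^3}$ elements. The norm of a linear form on $\mathcal P$ is at most twice its largest absolute value on $\mathcal N$. The *density observables* are
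$$\phi_s=\psi\circ X_{t',s},\qquad\psi\in\mathcal N,\quad t'\in N^{-2}\mathbb Z\cap[0,T].$$
They satisfy $\|a_s\|_\infty\prec R^{3/2}$ and $\|a\|\prec R^{5/2}$. By Cauchy–Schwarz, (7) and the transport of $g$,
$$\|J_s\|_2\le(2M)^{1/2}\|\nabla_vX_{t',s}\|_\infty\Big(\int|\nabla\psi|^2\rho_{t'}\Big)^{1/2}\le2Mb^{-1}e^{b|t'-s|}.\tag{14}$$
In total $|\mathcal F|\le e^{CR^3}$.

### 2.4 Splitting the force

Near the origin, $K$ is the sum of $c_dx/|x|^d$ and a field with harmonic components. Away from the origin, $K$ itself has harmonic components. Newton's theorem therefore gives
$$K_r(x)=K(x)-c_d\frac x{|x|^d}\int_{|y|>|x|/r}\chi*\chi(y)\,dy.$$

Let $K^*=K_{\max(r,\delta)}$. Then $|\nabla^nK^*|\le C(|x|+\delta)^{1-d-n}$ for $n=0,1$.

The remainder $K^{\rm core}=K_r-K^*$ vanishes unless $d=2$ and $r<\delta$. In that case $K^{\rm core}(x)$ is a nonnegative multiple of $x$, is supported in $|x|\le2\delta$, and is bounded by $1/|x|$. Put $F_{ij}=\frac\lambda NK^{\rm core}(x_{ij})$.

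Let $\vartheta$ be a smooth radial cutoff, equal to 1 on $B_{1/2}$ and supported in $B_1$. Put $K^{\rm near}=\vartheta(x/\ell)K^*$ and $K^{\rm far}=K^*-K^{\rm near}$. Let $K^{\rm lo}$ be the Fourier projection of $K_r$ on $|k|\le R$, and let $K^{\rm mid}=K^{\rm far}-K^{\rm lo}$. Then
$$K_r=K^{\rm core}+K^{\rm near}+K^{\rm mid}+K^{\rm lo},$$
and all four pieces are odd. We write $h^{\rm core},h^{\rm near},h^{\rm mid},h^{\rm lo}$ for the corresponding kernels.

We have $|\hat K_r(k)|\le1/(2\pi|k|)$ and $\|K^{\rm near}\|_1+\|K^{\rm core}\|_1\le C\ell$. Hence $\|K^{\rm lo}\|_2^2\le CR$, and
$$\sup_k|\hat K^{\rm mid}(k)|\le\frac CR,\qquad\|H\|_2^2\prec\frac m{R^5},\qquad\frac mN\|H\|_\infty\le C\alpha\qquad(H=K^{\rm far},K^{\rm mid},K^{\rm lo}).\tag{15}$$

## 3. Estimates for independent particles

Fix $s\in[0,T]$. In this section $z_1,\dots,z_N$ are independent with law $g=g_s$, and $D_i$ is defined by the right side of (11). We call an estimate *typical* if it fails with probability at most $Ce^{-12m}$.

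### 3.1 Three concentration inequalities

By Bernstein's inequality, for each bounded $\varphi$, typically
$$|\langle\varphi,\nu\rangle|\le C\Big(\|\varphi\|_{L^2(g)}\sqrt{m/N}+\|\varphi\|_\infty\,m/N\Big).\tag{16}$$

For a bounded symmetric kernel $h$, let $\|h\|_{\rm op}$ be its operator norm on $L^2(g)$, and let $\|h\|_{\infty,2}=\sup_z\|h(z,\cdot)\|_{L^2(g)}$. We use the Giné–Latała–Zinn inequality [GLZ, §3], in the undecoupled form that follows from [PM]. It states that, with probability at least $1-Ce^{-u}$,
$$|U_s[h]|\le C\Big(\|h\|_{L^2(g\otimes g)}u^{1/2}+\|h\|_{\rm op}u+\|h\|_{\infty,2}\frac{u^{3/2}}{\sqrt N}+\|h\|_\infty\frac{u^2}N\Big).$$
(The projection $\pi_s$ increases each of these norms by a factor of at most 4.) Since $m\le\sqrt N$, typically
$$|U_s[h]|\le C\Big(\|h\|_{\infty,2}\sqrt m+\|h\|_{\rm op}\,m+\|h\|_\infty\,m^2/N\Big).\tag{17}$$

The third inequality is the moment method for upper tails, as in [JOR].

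**Lemma 4.** *Let $H\ge0$ be a function of $k\le3$ variables. For $B\subset\{1,\dots,k\}$, let $H_B$ be the supremum, over the variables in $B$, of the $g$-integral of $H$ in the other variables. Typically,*
$$S:=\sum_{i_1,\dots,i_k\ \mathrm{distinct}}H(z_{i_1},\dots,z_{i_k})\le C\sum_Bm^{|B|}N^{k-|B|}H_B.$$

*Proof.* Expand $\mathbb ES^n$ and fix the first $n-1$ tuples. Classify the last tuple by the set $B$ of positions that carry an index already used. There are at most $(3n)^{|B|}N^{k-|B|}$ such tuples, and integrating the new variables gives at most $H_B$. By induction,
$$\mathbb ES^n\le\Big(\sum_B(3n)^{|B|}N^{k-|B|}H_B\Big)^n.$$
Apply Markov's inequality with $n=\lceil12m\rceil$. ∎

We also use (16), and Lemma 4 with $k=1$, conditionally on $z_i$ for sums over $j\ne i$.

### 3.2 Long-range terms

**Lemma 5.** *The following estimates are typical.*

1. *For $\phi\in\mathcal F$: $\ |U_s[h^{\rm mid}_s]|\prec\|a\|m/R$ and $|U_s[h^{\rm lo}_s]|\prec\|a\|m$.*
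2. *For a density observable: $\ |\langle(K_r-K^{\rm lo})*J_s,\nu\rangle|\prec R^{-1}\sqrt{m/N}$.*
3. *For $\phi=\log g$ and $\psi\in\mathcal N$:*
$$\Big|\sum_ia_s(z_i)\cdot\nabla\psi(x_i)\Big|\prec\sqrt{Nm},\qquad\Big|\sum_ia_s(z_i)\cdot\beta_s(x_i)\Big|\prec\sqrt m.$$

*Proof.* We have $\|\int ug\,dv\|_2\le C\|u\|_{L^2(g)}$. Plancherel's theorem then gives $\|h^H\|_{\rm op}\le C\|a\|\sup_k|\hat H(k)|$. So (15) and (17) give part 1.

The function in part 2 has $L^2$ norm $\prec1/R$ by (14), and supremum $\prec R^2$. Apply (16).

The summands in part 3 are centred because $J=0$. Apply (16), using (9) and $\|\nabla\psi\|_\infty\le CR^{3/2}$. ∎

### 3.3 The near field

Put
$$\sigma(z,z')=\min(1,|x-x'|+|v-v'|),\qquad w_n(z,z')=(|x-x'|+\delta)^{-n}\mathbf 1_{|x-x'|\le\ell}.$$

**Lemma 6.** *Consider two characteristics of (2) on a time interval $I$ of length at most $\tau$. Along them, $\sigma$ varies by a factor of at most 2, and*
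$$\int_I\sigma\mathbf 1_{|x-x'|\le\xi}\,dt\le C\xi\quad(0<\xi\le2\ell),\qquad\int_I\sigma w_n\,dt\prec\delta^{1-n}\quad(n=d-1,\,d).$$

*Proof.* We have $(1+\|\nabla E\|_\infty)\tau\le1/100$. Gronwall's lemma for $|x-x'|+|v-v'|$ gives the first claim.

For the second, start at the first time at which $|x-x'|\le\xi$. Let $u$ be the relative velocity at that time. If $|u|\le\xi$, then $\sigma\le4\xi$ on $I$ and we are done.

Otherwise $\sigma\le\min(1,4|u|)$, and the relative velocity stays within $|u|/2$ of $u$. A lift of $x-x'$ to $\mathbb R^d$ then spends time at most $4\xi/|u|$ in each ball $B(k,\xi)$, $k\in\mathbb Z^d$. It meets at most $1+4|u|\tau$ of these balls. This proves the second claim.

The third follows from $w_n\le C\sum_\xi\xi^{-n}\mathbf 1_{|x-x'|\le\xi}$, where the sum is over dyadic $\xi\in[\delta,2\ell]$. ∎

For a kernel $h_t$, write $h_{t|s}(z,z')=h_t(\Phi_{t,s}z,\Phi_{t,s}z')$. Let $I_s=[s,\min(s+\tau,T)]$. For $\phi\in\mathcal F$, define an averaged kernel and a corrector:
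$$\bar h_s=\frac1\tau\int_{I_s}h^{\rm near}_{t|s}\,dt,\qquad c_s=\int_{I_s}\Big(1-\frac{t-s}\tau\Big)h^{\rm near}_{t|s}\,dt.$$
Define also the symmetric kernels and row sums
$$p=\alpha+w_{d-1},\qquad q_s=\tau\ell+\int_{I_s}(\tau\sigma w_d+w_{d-1})_{t|s}\,dt,$$
$$P_i=\frac1N\sum_{j\ne i}p(z_i,z_j),\qquad Q_i=\frac1N\sum_{j\ne i}q_s(z_i,z_j).$$
Lemma 6 and the transport of $g$ give, uniformly in $z$,
$$p\prec\delta^{1-d},\qquad\int p(z,\cdot)g_s\prec\alpha,\qquad q_s\prec\tau\delta^{1-d},\qquad\int q_s(z,\cdot)g_s\prec\tau\ell.\tag{18}$$

For $t\in I_s$ we have $|\nabla_vX_{t,s}|\le2\tau$ and $|\nabla\Phi_{t,s}|\le C$. Also $|K^{\rm near}|\le Cw_{d-1}$, $|\nabla K^{\rm near}|\le Cw_d$ and $|a(z)-a(z')|\le2\|a\|\sigma$. Hence $|\nabla_vc_s|\le C\|a\|q_s$. By (18) and $q_s\ge\tau\ell$,
$$|\nabla_v\pi_sc_s(z,z')|\prec\|a\|\,q_s(z,z').\tag{19}$$

**Lemma 7.** *The function $\kappa(s)=\iint p\,q_s\,g_sg_s$ satisfies $\int_0^T\kappa\prec m/R$. The following estimates are typical.*

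1. $|U_s[\bar h_s]|+|U_s[c_s]|\prec\|a\|m/R$.
2. $|D_i|\prec P_i+\sum_{j\ne i}|F_{ij}|$ *and* $Q_i\prec\tau\Theta$.
3. $\sum_iP_iQ_i\prec\kappa(s)+m/R$.

*Proof.* We first bound $\int\kappa$. The terms of $p\,q_s$ containing $\alpha$ or $\tau\ell$ contribute $\prec\tau$. The term $w_{d-1}(w_{d-1})_{t|s}$ contributes $\prec\tau\delta^{2-d}$, by Cauchy–Schwarz.

For the remaining term, evaluate the kernels along two independent characteristics with initial law $g_0$. Fubini's theorem and Lemma 6 give
$$\tau\int_0^T\!\!\int_{I_s}\mathbb E\big[w_{d-1}(s)\,(\sigma w_d)(t)\big]\,dt\,ds\le2\tau\int_0^T\mathbb E\Big[w_d(t)\int_{(t-\tau)_+}^t(\sigma w_{d-1})(s)\,ds\Big]dt\prec\tau\delta^{2-d},$$
since $\mathbb Ew_d(t)\le C\log N$. Now use (6).

*Part 1.* Both $|\bar h_s|$ and $|c_s|/\tau$ are at most $C\|a\|\sum_\xi\xi^{1-d}\gamma_\xi$. Here $\xi\in[\delta,2\ell]$ is dyadic and
$$\gamma_\xi=\frac1\tau\int_{I_s}(\sigma\mathbf 1_{|x-x'|\le\xi})_{t|s}\,dt.$$
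We have $\gamma_\xi\le C\xi/\tau$ and $\int\gamma_\xi(z,\cdot)g_s\le C\xi^d$. Thus $\|\gamma_\xi\|_{\infty,2}^2\le C\xi^{d+1}/\tau$, and Schur's test gives $\|\gamma_\xi\|_{\rm op}\le C\xi^d$. Summing over $\xi$,
$$\|\bar h_s\|_{\infty,2}\prec\|a\|\Big(\frac{\ell^{3-d}}\tau\Big)^{1/2}=\|a\|\Big(\frac m{R^5}\Big)^{1/2},\qquad\|\bar h_s\|_{\rm op}\prec\|a\|\ell,\qquad\|\bar h_s\|_\infty\prec\|a\|\frac{\delta^{2-d}}\tau.$$
The same bounds hold for $c_s$. Apply (17) and (6).

*Part 2.* In (11), the contribution of $K^{\rm far}$ is typically $\prec\alpha$, by (15) and (16). Also $|(K^{\rm near}+K^{\rm core})*\rho_s|+|\beta_s|\prec\alpha$. Bounding the remaining terms by their absolute values gives the estimate of $D_i$. Lemma 4 and (18) give $Q_i\prec\tau\ell+\tau\Theta$.

*Part 3.* We have $\sum_iP_iQ_i=N^{-2}\sum_i\sum_{j,k\ne i}p(z_i,z_j)q_s(z_i,z_k)$.

For the terms with $j\ne k$, apply Lemma 4 to $H=p(z_1,z_2)q_s(z_1,z_3)$. By (18) and symmetry,
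$$H_B\prec\alpha\tau\ell\quad(|B|\le1),\qquad H_B\prec\alpha\tau\delta^{1-d}\quad(|B|=2),\qquad H_B\prec\tau\delta^{2-2d}\quad(|B|=3).$$
These terms therefore contribute $\prec N\alpha\tau\ell+m\tau\alpha\Theta+m\tau\Theta^2$.

For the terms with $j=k$, apply Lemma 4 to $H=p\,q_s$. They contribute $\prec\kappa(s)+\tau\ell\Theta+\tau\Theta^2$. Conclude with (6). ∎

### 3.4 Speeds and particle counts

**Lemma 8.** *Typically, $\max_i|v_i|\le Cm$ and $W_1(\mu^N,f_s)\prec N^{-1/(2d)}$. For $d=2$ the following are also typical.*

1. $\frac1N\sum_{j\ne i}|K^*(x_{ij})|\le C\Theta$.
2. *At most $Cm$ particles lie within distance $N^{-1/2}$ of $x_i$.*
3. *The number of pairs with $|v_i|,|v_j|\le m^2$ and $\min_{0\le t\le\ell}|x_{ij}+tv_{ij}|\le4\delta$ is $\prec m^6N^{1/8}$.*

*Proof.* Let $V=N^\theta$. Since $\int e^{|v|/2}g\le e^{C\lambda}$, we have $\int e^{(|v|-V)_+/2}g\le1+1/N$. By the exponential Markov inequality, typically $\sum_i(|v_i|-V)_+\le Cm$. This bounds the speeds.

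Let $\Xi$ be the supremum of $\langle\varphi,\nu\rangle$ over 1-Lipschitz functions with $|\varphi|\le V+1$. Truncating test functions gives
$$W_1(\mu^N,g)\le\Xi+\langle(|v|-V)_+,\mu^N+g\rangle.$$
By [FG, Theorem 1],
$$\mathbb E\,\Xi\le\mathbb EW_1(\mu^N,g)\le C\Big(1+\int|v|^2g\Big)^{1/2}N^{-1/(2d)}.$$
By the bounded differences inequality, typically $\Xi\le\mathbb E\,\Xi+CV\sqrt{m/N}$. Finally $W_1(f_s,g_s)\prec1/N$. This proves the Wasserstein bound.

Parts 1 and 2 are Lemma 4 with $k=1$. In part 3, fix $z_i$. The admissible $z_j$ form a set of Lebesgue measure at most $Cm^4\cdot m^2\ell\delta$, and $g\prec1$. Lemma 4 bounds the number of pairs by $\prec N^2m^6\ell\delta+m^2\prec m^6N^{1/8}$. ∎

## 4. Transfer to the particle dynamics

Call a time $s$ *good* if $Z(s)$ satisfies all the typical estimates of Lemmas 5, 7 and 8, for every $i$, every $\phi\in\mathcal F$ and every $\psi\in\mathcal N$. Otherwise call it *bad*. There are at most $e^{CR^3}$ such estimates, and $m\ge R^6$. So (10) gives, for each fixed $s$,
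$$\mathbb P(s\le T_*\text{ and }s\text{ is bad})\le e^{-9m}.\tag{20}$$

**Lemma 9.** *There is an event $\Omega$ with $\mathbb P(\Omega^c)\le Ce^{-R^4}$ on which the following hold.*

1. *The bad times in $[0,T_*]$ have measure at most $e^{-8m}$. All multiples of $\ell$ in $[0,T_*]$, including $0$, are good.*
2. *Every density observable satisfies $|\langle\phi_0,\nu_0\rangle|\le CR^2N^{-1/2}$.*
3. *If $d=2$, then $|x_{ij}(t)|\ge e^{-3m}$ for all $i\ne j$ and $t\le T_*$.*

*Proof.* Part 1 follows from (20), Markov's inequality and a union bound.

For part 2, note that $\|\phi_0\|_{L^2(g_0)}\le C$ and $\|\phi_0\|_\infty\le CR^{1/2}$. Use Bernstein's inequality with failure probability $e^{-2R^4}$, and a union bound.

For part 3, we may assume that time 0 is good. Outside an event of probability $CN^2e^{-6m}$, all initial distances exceed $2e^{-3m}$. The potential $\chi_r*\chi_r*G$ lies between $-C$ and $C+\log(1/|x|)$. Conservation of energy then bounds all speeds by $N$ at all times.

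Suppose a distance reaches $e^{-3m}$ by time $T_*$. It was then at most $2e^{-3m}$ during a preceding interval of length $e^{-3m}/(2N)$. By (10), the expected time in $[0,T_*]$ during which some distance is at most $2e^{-3m}$ is at most $CN^2e^{-5m}$. So this event has probability at most $CN^3e^{-2m}$. ∎

From now on we work on $\Omega$. On $[0,T_*]$, all accelerations and all the integrands used below are at most $e^{4m}$. **Bad times therefore contribute at most $e^{-4m}$ to any of these time integrals**, and we omit this contribution.

Every $t\le T_*$ lies within $2e^{-8m}$ of a good time in $[0,t]$. In particular,
$$\max_i|v_i(t)|\le Cm,\qquad W_1(\mu_t^N,f_t)\prec N^{-1/(2d)}\qquad(0\le t\le T_*).\tag{21}$$
It remains to prove that $T_*=T$.

## 5. The closest encounters in dimension two

The next lemma is deterministic. It assumes nothing about relative velocities and allows many particles to meet at once.

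**Lemma 10.** *Let $n$ particles in $\mathbb R^2$ satisfy $\dot x_i=v_i$ and $\dot v_i=\sum_{j\ne i}F_{ij}+e_i$ on $[t_0,t_1]$. Suppose that $F_{ij}=-F_{ji}$ is a nonnegative multiple of $x_{ij}$. Suppose also that, for some $\gamma>0$, $\Lambda\ge1$ and $u=\gamma\Lambda$,*
$$|F_{ij}|\le\frac\gamma{|x_{ij}|}\mathbf 1_{|x_{ij}|\le1},\qquad|x_{ij}|\ge e^{-\Lambda},\qquad\int|e_i|\,dt\le\sqrt u.$$
*Then, with a numerical constant $C$,*
$$\mathcal I:=\sum_{i\ne j}\int|F_{ij}|\,dt\le Cn^{10}\sqrt u,\qquad\mathcal J:=\sum_{i\ne j}\int|F_{ij}||v_{ij}|\,dt\le Cn^{12}u.$$

*Proof.* Let $\mathcal V=\sqrt u+\max_{i,t}|v_i(t)-v_i(t_0)|$.

*Step 1: one passage.* Suppose that $|v_{ij}-w|\le|w|/2$ on a subinterval, for a fixed vector $w\ne0$. Then $y=x_{ij}\cdot w/|w|$ satisfies $\dot y\ge|v_{ij}|/3$. Over this subinterval,
$$\int|F_{ij}||v_{ij}|\,dt\le3\gamma\int_{-1}^1\frac{dy}{\max(|y|,e^{-\Lambda})}\le12u.\tag{22}$$

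*Step 2: $\mathcal I\le Cn^3\mathcal V$.* Join $i$ and $j$ if $|v_{ij}(t_0)|\le4\mathcal V$, and consider the connected components of this graph.

If $i$ and $j$ lie in different components, then (22) applies on the whole interval and $|v_{ij}|\ge2\mathcal V$. Hence $\int|F_{ij}|\le6u/\mathcal V\le6\mathcal V$.

Within a component $\mathcal C$ we have $|v_{ij}|\le4n\mathcal V$. Write $\hat x=x/|x|$ and $\hat0=0$. The functional
$$\mathcal M=\sum_{i,j\in\mathcal C}v_{ij}\cdot\hat x_{ij}$$
satisfies $|\mathcal M|\le4n|\mathcal C|^2\mathcal V$. By convexity of the norm, $\dot{\mathcal M}\ge2\sum_{i,j\in\mathcal C}\dot v_i\cdot\hat x_{ij}$.

The forces internal to $\mathcal C$ contribute to the right side
$$\sum_{i\ne k\in\mathcal C}\ \sum_{j\in\mathcal C}F_{ik}\cdot(\hat x_{ij}-\hat x_{kj})\ge2\sum_{i\ne k\in\mathcal C}|F_{ik}|.$$
Indeed, every term is nonnegative because $x\mapsto\hat x$ is monotone, and the terms $j=i$ and $j=k$ each equal $|F_{ik}|$.

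The other forces contribute at most $14n|\mathcal C|^2\mathcal V$ in absolute value after integration in time. Summing over components proves the claim.

*Step 3: $\mathcal J\le Cn^5\mathcal V\sqrt u$.* By Step 2, the total variation of $v_{ij}$ is at most $Cn^3\mathcal V$. Cut $[t_0,t_1]$ into at most $Cn^3\mathcal V/\sqrt u$ intervals on which this variation is at most $\sqrt u$. On each of them, either $|v_{ij}|\le3\sqrt u$ throughout or (22) applies. Hence
$$\mathcal J\le3\sqrt u\,\mathcal I+Cn^5\mathcal V\sqrt u\le Cn^5\mathcal V\sqrt u.$$

*Step 4: $\mathcal V\le Cn^7\sqrt u$.* We may assume $\mathcal V\ge2\sqrt u$. Then for some $i$, the function $|v_i(t)-v_i(t_0)|$ takes every value in $[0,\mathcal V/2]$.

Put $\zeta=\mathcal V/(8n)$. The intervals of radius $\zeta$ around the $n$ numbers $|v_j(t_0)-v_i(t_0)|$ do not cover $[0,\mathcal V/2]$. So at some time $t$ we have $|v_i(t)-v_j(t_0)|\ge\zeta$ for every $j$.

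Take a smooth $\Psi\ge0$ supported in the open ball $B(v_i(t),\zeta)$, equal to 1 at its centre, with $|\nabla^k\Psi|\le C\zeta^{-k}$ for $k=1,2$. Using $F_{jk}=-F_{kj}$, we get
$$1\le\sum_j\big[\Psi(v_j(t))-\Psi(v_j(t_0))\big]\le C\zeta^{-2}\mathcal J+C\zeta^{-1}n\sqrt u\le Cn^7\frac{\sqrt u}{\mathcal V}.$$
This bounds $\mathcal V$. Steps 2 and 3 finish the proof. ∎

**Lemma 11.** *For $d=2$, on $\Omega$,*
$$\int_0^{T_*}\sum_{i\ne j}|F_{ij}|\,dt\prec m^{17}N^{3/8},\qquad\int_0^{T_*}\sum_{i\ne j}|F_{ij}||v_{ij}|\,dt\prec m^{19}N^{-1/8}\le1.$$

*Proof.* Cut $[0,T_*]$ at the multiples of $\ell$. This gives at most $CN^{3/4}$ windows, each starting at a good time.

At the start of a window, join particles at distance at most $m^2\ell$, and call the connected components *groups*. Since $Cm^3\ell<N^{-1/2}$, Lemma 8(2) shows that each group has at most $Cm$ particles. By (21), different groups stay more than $2\delta$ apart during the window. Each group stays in a small ball, which we lift to $\mathbb R^2$.

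Put $e_i=\frac\lambda N\sum_{j\ne i}K^*(x_{ij})$, the sum being over all particles. By Lemma 8(1), its integral over the window satisfies $\int|e_i|\prec\ell\Theta=mN^{-5/8}$. In particular $\int|e_i|\le N^{-1/2}$.

Lemma 10 therefore applies to each group, with $\gamma=\lambda/N$ and $\Lambda=3m$. It gives
$$\mathcal I\prec m^{11}N^{-1/2},\qquad\mathcal J\prec m^{13}N^{-1}.$$

A group contributes only if two of its particles come within $2\delta$ of each other. Until this first happens, its particles feel only the forces $e_i$. They thus stay within $\ell N^{-1/2}\le\delta$ of their free flights. So a contributing group contains a pair counted in Lemma 8(3).

Over all windows there are therefore $\prec m^6N^{7/8}$ contributing groups. Multiplying gives both bounds. Finally $m^{19}=R^{114}\le N^{1/8}$. ∎

## 6. Proof of Theorem 2

### Step 1: the quadratic term

We claim that on $\Omega$, for all $\phi\in\mathcal F$ and $t\le T_*$,
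$$\Big|\int_0^tU_s\big[h_s^{\rm mid}+h_s^{\rm core}+h_s^{\rm near}\big]\,ds\Big|\prec\|a\|\frac mR.\tag{23}$$

The term $h^{\rm mid}$ is covered by Lemma 5(1).

The term $h^{\rm core}$ occurs only for $d=2$. Since $\|K^{\rm core}\|_1\le C\delta$,
$$|U_s[h_s^{\rm core}]|\le C\|a\|\Big(\sum_{i\ne j}|F_{ij}|(|v_{ij}|+\delta)+N\delta\Big).$$
By Lemma 11, its time integral is $\prec\|a\|$.

For the near term, the derivative of $c_s$ along two characteristics of (2) is $\bar h_s-h^{\rm near}_s$. The projection $\pi_s$ commutes with this derivative, because $g$ is transported. Along the particle dynamics we therefore have
$$\frac d{ds}U_s[c_s]=U_s[\bar h_s]-U_s[h_s^{\rm near}]+\frac2N\sum_{i\ne j}D_i\cdot\nabla_v\pi_sc_s(z_i,z_j).$$
Integrate from 0 to a good time $t$. By (19) and Lemma 7,
$$\Big|\int_0^tU_s[h_s^{\rm near}]\,ds\Big|\prec\|a\|\Big(\frac mR+\int_0^T\kappa+\tau\Theta\int_0^{T_*}\sum_{i\ne j}|F_{ij}|\,ds\Big).$$
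The last term vanishes for $d=3$. For $d=2$ it is $\prec m^{18}N^{-1/4}\le1$, by Lemma 11. This proves (23) for good $t$, and hence for all $t\le T_*$.

### Step 2: low frequencies

Put
$$y(t)=\sup\{\langle\psi,\nu_t\rangle:\ \psi\in\mathcal P,\ \|\nabla\psi\|_2\le1\},\qquad y_*=R^{-1}\sqrt{m/N}\ge R^2N^{-1/2}.$$
Take a density observable $\phi_s=\psi\circ X_{t',s}$ with $t'\le T_*$. Divide (13) by $N$ and integrate over $[0,t']$. Since $\langle\phi_s,g_s\rangle$ is constant, this expresses $\langle\psi,\nu_{t'}\rangle$ as a sum of five terms.

- The initial term is at most $Cy_*$, by Lemma 9(2).
- The quadratic term is $\prec R^{5/2}m/N\le y_*$, by (23) and Lemma 5(1).
- The term containing $\beta$ is $\prec R^{3/2}N^{-1/2}\le y_*$, by (9).
- The term containing $(K_r-K^{\rm lo})*J_s$ is $\prec y_*$, by Lemma 5(2).
- The term containing $K^{\rm lo}*J_s$ is at most $\lambda\int_0^{t'}\|J_s\|_2\,y(s)\,ds$. This is because $K^{\rm lo}*J_s\in\mathcal P$ and $\|\nabla K^{\rm lo}*J_s\|_2\le\|J_s\|_2$.

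Take the maximum over $\psi\in\mathcal N$, and use (14) together with $\lambda/b\le1/\varepsilon$. By (21), $y$ is $N$-Lipschitz on $[0,T_*]$, so passing from the grid of times $t'$ to all times costs at most $1/N$. We obtain
$$y(t)\le N^{c\theta}y_*+\frac{4M}\varepsilon\int_0^te^{b(t-s)}y(s)\,ds\qquad(t\le T_*).$$
Gronwall's lemma for $e^{-bt}y(t)$ gives
$$y(t)\le N^{c\theta}e^{C/\varepsilon}y_*\prec y_*.\tag{24}$$

### Step 3: the likelihood ratio stays small

Take $\phi=\log g$, so that $J=0$. By (12) and $K^{\rm lo}(0)=0$,
$$U_s[h_s^{\rm lo}]=\sum_ia_s(z_i)\cdot(K^{\rm lo}*\nu_s)(x_i)+\frac1N\sum_ia_s(z_i)\cdot(K^{\rm lo}*\rho_s)(x_i).$$
The field $K^{\rm lo}*\nu_s$ equals $\nabla\psi$ for some $\psi\in\mathcal P$ with $\|\nabla\psi\|_2\le y(s)$. At good times, Lemma 5(3) and (24) therefore give
$$|U_s[h_s^{\rm lo}]|\prec\sqrt{Nm}\,y(s)+R^{1/2}\prec m/R.$$

The left side of (13) is now $-\dot L_t$. Combining the last bound with (23) and the second estimate of Lemma 5(3), we find $|L_t|\prec m/R$ on $[0,T_*]$. Hence $L_{T_*}\le mR^{-1/2}<m$. Since $L$ is continuous, **$T_*=T$ on $\Omega$.**

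### Step 4: conclusion

Return to the initial law $f_0^{\otimes N}\le4g_0^{\otimes N}$. The event $\Omega$ has probability at least $1-4Ce^{-R^4}\ge1-e^{-R}$. On it, (21) gives the Wasserstein estimate.

For the marginals, condition on $\{L_t\le m\}\supset\Omega$. By (10), the conditional law of $Z(t)$ has density at most $8e^mg_t^{\otimes N}$. Its entropy relative to $g_t^{\otimes N}$ is thus at most $m+3$.

This law is symmetric. By superadditivity of relative entropy, its $k$-marginal has entropy at most $2k(m+3)/N$ relative to $g_t^{\otimes k}$. Pinsker's inequality and $\|g_t-f_t\|_1\le2/N$ give
$$\|F_{N,k}(t)-f_t^{\otimes k}\|_1\le2\sqrt{k(m+3)/N}+2e^{-R}+2k/N.$$
Since $m=R^6$ for $d=2$ and $m=R^6N^{1/4}$ for $d=3$, Theorem 2 follows. ∎

## 7. Proof of Theorem 3

We use Loeper's inequality ([Lo] for $p=2$, [IJ] for $1<p<\infty$). For bounded probability densities on $\mathbb T^d$, it states
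$$\|K*(\rho_1-\rho_2)\|_p\le C_p\max_i\|\rho_i\|_\infty^{1-1/p}\,W_p(\rho_1,\rho_2).\tag{25}$$
As in [La, GPI], we bound mollified densities by Wasserstein distances. The logarithmic loss in those papers is avoided by using only the Lipschitz constant of the reference field.

**Lemma 12.** *Let $p\in\{2,4\}$ and $r>0$. Let the probability measures $\mu_t$ be transported by their own force $\lambda K_r*\rho_\mu$. Let the probability measures $\bar\mu_t$ be transported by a force $B=\lambda K_r*\rho_{\bar\mu}+\beta$. Assume on $[0,T]$ that $\|\nabla B\|_\infty\le M'\lambda$, and that $\rho_{\bar\mu}$ gives mass at most $M'r^d$ to every ball of radius $r$. There is $C=C(M',T,\chi)$ such that, if*
$$w:=e^{C/\varepsilon}\big(W_p(\mu_0,\bar\mu_0)+\|\beta\|_\infty\big)\le r^{1+d/p},$$
*then the following hold on $[0,T]$:*

- $W_p(\mu_t,\bar\mu_t)\le w$;
- *$\rho_\mu$ gives mass at most $Cr^d$ to every ball of radius $r$;*
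- $\|\nabla K_r*(\rho_\mu-\rho_{\bar\mu})\|_\infty\le C$.

*Proof.* Transport an optimal initial coupling by the two flows, obtaining random points $(X,V)$ and $(\bar X,\bar V)$. Put
$$\mathcal D=\varepsilon^{-1}\|X-\bar X\|_{L^p}+\|V-\bar V\|_{L^p}.$$
As long as $\mathcal D\le r^{1+d/p}$, Markov's inequality gives $\mathbb P(|X-\bar X|>r)\le r^d$. This proves the bound on balls. It also gives $\chi_r*\rho_\mu\le C$ and $\chi_r*\rho_{\bar\mu}\le C$.

Let $u=K*\chi_r*(\rho_\mu-\rho_{\bar\mu})$. Convolution does not increase $W_p$, so (25) gives $\|u\|_p\le C\|X-\bar X\|_{L^p}$. By Jensen's and Hölder's inequalities,
$$\mathbb E|\chi_r*u(X)|^p\le\int|u|^p\,\chi_r*\rho_\mu\le C\|u\|_p^p,\qquad\|\nabla\chi_r*u\|_\infty\le Cr^{-1-d/p}\|u\|_p\le C.$$
Now
$$\frac d{dt}(V-\bar V)=\lambda\chi_r*u(X)-\beta(X)+B(X)-B(\bar X).$$
Hence $\dot{\mathcal D}\le C\varepsilon^{-1}\mathcal D+\|\beta\|_\infty$. If the constant in $w$ is large enough, Gronwall's lemma gives $\mathcal D\le w/2$. By continuity, these bounds hold on all of $[0,T]$. ∎

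To prove Theorem 3, let $f^r$ solve the Vlasov equation with the smooth kernel $\lambda K_r$ and initial datum $f_0$.

First apply Lemma 12 with $p=4$, $\mu=f^r$ and $\bar\mu=f$. Here $\|\beta\|_\infty\le C\lambda r^2$. Since $1+d/4\le7/4$ and $r\le e^{-A/\varepsilon}$, the smallness condition holds for large $A$. We obtain $W_4(f^r_t,f_t)\le r$, the bound on balls for $\rho_{f^r}$, and $\|\nabla K_r*\rho_{f^r}\|_\infty\le C$.

Next apply the lemma with $p=2$, $\mu=\mu^N$, $\bar\mu=f^r$ and $\beta=0$. The empirical measure is transported by its own force because $K_r(0)=0$. The smallness condition is (5). We obtain $W_2(\mu^N_t,f^r_t)\le r$, and the triangle inequality completes the proof. ∎
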